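\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\curl}{\mathop{\rm curl}}
\newcommand{\dist}{\mathop{\rm dist}}
\renewcommand{\Re}{{\rm Re\,}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\oone}{{\bf 1}}
\newcommand{\jr}{\langle r\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
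\newcommand{\proof}{{\noindent \bf Proof:\ }}
\def\QED{\mbox{}\hfill$\Box$}

\begin{document}

\title{Spontaneous formation of Burgers vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Burgers vortex is the standard model for the thin tubes of vorticity
seen in three-dimensional flows, but it is sustained by an imposed linear
strain of infinite energy. We prove that it arises by itself in unforced
Navier-Stokes flows of finite energy. For any $\alpha\in\R$ we construct a
real-analytic initial velocity, periodic in one direction and independent
of the viscosity $\nu$, whose evolution develops at a time of order
$\log(1/\nu)$ a Burgers vortex of circulation $\alpha\nu$, with radius of
order $\sqrt\nu$ and length of order one. The vortex persists for at least
a fixed fraction of its formation time, and the vorticity is described in
the supremum norm. We also show that, in the whole space $\R^3$, smooth
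perturbations of size $\nu$ of a steady vortex ring produce the same structure.
\end{abstract}

\section{Introduction}\label{intro}

In simulations of turbulence the most intense vorticity is found in
slender tubes with a nearly Gaussian cross-section \cite{JWSR}. The
accepted explanation goes back to Burgers \cite{Bu}: the large eddies
stretch a weak ambient vorticity and squeeze it towards a line, until
viscosity stops the contraction. Burgers replaced the large eddies by a
linear straining flow and found an exact equilibrium, which has since
served as a basic building block in models of the small scales
\cite{Lu,MKO}.

The mathematical theory of this model is well developed. Gallay and Wayne
proved that the axisymmetric vortex is globally stable under
two-dimensional perturbations \cite{GW1}, and constructed stable vortices
in a weakly asymmetric strain for all Reynolds numbers \cite{GW2}. Larger
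asymmetries were treated in \cite{GW3,Ma}, and Gallay and Maekawa
established three-dimensional stability of the axisymmetric vortex
\cite{GM1}. In all these works the strain is prescribed, constant in time,
and linear up to infinity. As the survey \cite{GM2} points out, this is not
realistic, and such results do not tell whether a flow of finite energy,
left to itself, ever produces a Burgers vortex. The rigorous studies of
thin viscous vortices in more realistic surroundings, such as
\cite{Ga,BGH,DG}, start from a vorticity that is already concentrated. The
recent constructions of Navier-Stokes singularities, see \cite{LR} and the
comparison with Burgers' model in \cite{AI}, use an external force.

The purpose of this paper is to show that Burgers vortices of any Reynolds
number do form, without force, boundary or imposed strain, from initial data
that contain no small scale. To our knowledge this is the first result of
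that kind. We obtain the time of formation, the circulation, and the shape
of the tube along its entire length.

To be precise, consider the Navier-Stokes equations
\begin{equation}\label{NS}
  \partial_t u+u\cdot\nabla u+\nabla p\,=\,\nu\Delta u~,\qquad
  \nabla\cdot u\,=\,0~,
\end{equation}
in $\cD=\R^2\times(\R/L\Z)$, where $L=\infty$ means $\cD=\R^3$. We write
$x=(x_h,z)$ and use cylindrical coordinates $(r,\theta,z)$. The Burgers
vortex with strain rate $\sigma>0$ and circulation $\alpha\nu$ is the flow
\begin{equation}\label{burgers}
  u\,=\,\sigma\Bigl(-\frac{x_h}2,z\Bigr)+\frac{\alpha\nu}{2\pi r}
  \Bigl(1-e^{-\sigma r^2/(4\nu)}\Bigr)e_\theta~,\qquad
  \curl u\,=\,\alpha\sigma\,G\bigl(x_h\sqrt{\sigma/\nu}\bigr)\,e_z~,
\end{equation}
where $G(y)=(4\pi)^{-1}e^{-|y|^2/4}$. Its Reynolds number is $|\alpha|$.

The large eddy will be a vortex ring, seen in the frame that moves with
it. In this paper a {\em ring} is an axisymmetric steady solution $U$ of the
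Euler equations in $\cD$ such that $U+\frac23e_z\in H^k(\cD)$ for all $k$,
and such that the velocity $w(z)=U_z(0,z)$ on the axis has exactly two zeros
$z=0$ and $z=\ell\in(0,L)$, with
$$
  \gamma\,:=\,w'(0)\,=\,-w'(\ell)\,>\,0~.
$$
The constant $\frac23e_z$ is removed by a Galilean transformation, after
which all flows below have finite energy. We denote $\Omega=\curl U$. The
unstable manifold of the origin is the interval $J=(\ell-L,\ell)$ of the
axis, and the mean strain rate between $0$ and $z\in J$ is
$$
  \sigma(z)\,=\,\frac{w(z)}{z}\,>\,0~,\qquad \sigma(0)\,=\,\gamma~.
$$
This function vanishes at both ends of $J$. We extend it periodically if
$L<\infty$, and by zero if $L=\infty$. Finally we set
\begin{equation}\label{Bdef}
  \cB^{\alpha,\nu}(x)\,=\,\alpha\,\sigma(z)\,
  G\bigl(x_h\sqrt{\sigma(z)/\nu}\bigr)\,e_z~,\qquad
  T_\nu\,=\,\frac1\gamma\log\frac1\nu~.
\end{equation}
Each cross-section of $\cB^{\alpha,\nu}$ over $J$ is thus a Burgers vortex
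of circulation $\alpha\nu$. Our main result is:

\begin{theorem}\label{thm1}
There exists $L<\infty$ with the following property. For any $\alpha\in\R$
there exist a real-analytic ring $U$ in $\cD$, with
$\|\Omega\|_{L^\infty}\le6$ and $|\gamma-2|<0.01$, and positive constants
$\kappa,\nu_0,C$, such that for all $\nu\in(0,\nu_0]$ the solution $u^\nu$ of
\eqref{NS} with initial data $U$ is smooth on $[0,(1{+}\kappa)T_\nu]$, and
its vorticity $\omega^\nu$ satisfies
\begin{align}\label{before}
  \|\omega^\nu(t)-\Omega\|_{L^\infty}&\,\le\,C\,e^{\gamma(t-T_\nu)}~,
  &&0\le t\le T_\nu~,\\ \label{after}
  \|\omega^\nu(t)-\Omega-\cB^{\alpha,\nu}\|_{L^\infty}&\,\le\,
  C\bigl(e^{-\gamma(t-T_\nu)}+\nu^\kappa\bigr)~,
  &&T_\nu\le t\le(1{+}\kappa)T_\nu~.
\end{align}
\end{theorem}

The initial data do not depend on $\nu$, and under the Euler evolution they
would never change. For small $\nu>0$ nothing is visible until a time close
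to $T_\nu$. Then, within a time of order one, a tube of aspect ratio
$\nu^{-1/2}$ appears and becomes stationary. Its peak vorticity
$|\alpha|\gamma/(4\pi)$ exceeds the initial maximum by as large a factor as
we wish. In particular, $T_\nu$ is the sharp time of validity of the
inviscid limit for the vorticity in $L^\infty$ when $\alpha\ne0$. We shall
also see that the rescaled velocity near the stagnation point converges to
the exact solution \eqref{burgers}, strain included, and that the result
survives small perturbations without any symmetry.

Our second result concerns the whole space. Here the circulation is supplied
by a smooth perturbation which tends to zero with the viscosity.

\begin{theorem}\label{thm2}
There exists a ring $U$ in $\R^3$, without swirl and with compactly supported
vorticity, which has the following property. For any $\alpha\in\R$ and any
$\delta>0$ there exist a divergence-free field $V\in C_c^\infty(\R^3)$ and
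positive constants $\tau,\nu_0$ such that, for all $\nu\in(0,\nu_0]$, the
solution of \eqref{NS} with initial data $U+\nu V$ is smooth on
$[0,T_\nu+\tau+\delta^{-1}]$ and satisfies
$$
  \|\omega^\nu(t)-\Omega-\cB^{\alpha,\nu}\|_{L^\infty}\,\le\,\delta~,\qquad
  T_\nu+\tau\le t\le T_\nu+\tau+\delta^{-1}~.
$$
\end{theorem}

The mechanism behind Theorem~\ref{thm1} is the following. Our rings are close
to Hill's spherical vortex. Their stream function $\psi$ vanishes on a nearly
spherical surface $S$, along which the fluid travels from the front pole
$z=\ell$ to the rear pole $z=0$. They carry a weak swirl $rU_\theta=F(\psi)$,
with $F(0)=F'(0)=0$. A material circle on $S$ has initially no circulation,
but viscosity violates Kelvin's theorem, and between the two poles the circle
acquires the circulation $\alpha\nu$, where
\begin{equation}\label{alpha}
  \alpha\,=\,F''(0)\int_S|\nabla\psi|\dd S~.
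\end{equation}
Its radius then shrinks like $e^{-\gamma t/2}$ and reaches $\sqrt\nu$ at time
$T_\nu$. The circles that follow bring the same circulation, and this is why
the vortex is steady. For a prescribed velocity field, Gaussian tubes of the
form \eqref{Bdef} were found by formal asymptotics in the theory of magnetic
flux ropes \cite{GPW}.

The difficulty is that the perturbation is amplified by the factor
$e^{\gamma T_\nu}=1/\nu$, through the well-known instability of hyperbolic
stagnation points \cite{FV,LH}. We have to follow this instability beyond its
saturation, and to show that nothing else grows as fast. In
Section~\ref{rings} we construct the rings. In Section~\ref{linear} we prove
two linear estimates, and in Section~\ref{estimates} we deduce that all
components of the vorticity perturbation grow at most like $\nu e^{1.5t}$,
except for the axial component near the axis. That component solves a scalar
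equation, which is analyzed in Section~\ref{formation} by means of Lundgren's
transformation \cite{Lu}, an exact identity on $S$, and the maximum principle.
The decimal exponents used below only serve to order various rates between
$\gamma/2\approx1$ and $\gamma\approx2$.


\section{Smooth rings close to Hill's vortex}\label{rings}

Steady rings near Hill's vortex were first constructed by Norbury \cite{No},
and smooth ones, with or without swirl, by Radu and Stevenson \cite{RS}. We
need a periodic version, a prescribed value of \eqref{alpha}, and a stability
inequality, so we give a complete construction. The inequality is the
linearized form of a variational property of Hill's vortex, see
\cite{Wan,Ch}.

For a function $\psi=r^2\phi(r,z)$ we set $b[\psi]=\curl(\psi e_\theta/r)$.
The components of $b=b[\psi]$ are
\begin{equation}\label{bdef}
  b_r\,=\,-r\partial_z\phi~,\qquad b_z\,=\,2\phi+r\partial_r\phi~,
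  \qquad\hbox{and}\qquad
  b[\psi_1]\cdot\nabla\psi_2\,=\,-b[\psi_2]\cdot\nabla\psi_1~.
\end{equation}
Following \cite{Ni}, we also regard $\phi$ as a function of
$X=(X',z)\in\R^4\times(\R/L\Z)$, with $r=|X'|$ and $|z|\le L/2$, so that
${\rm d}X=\pi r^2\dd x$. The field $U=b[\psi]+F(\psi)e_\theta/r$ is a steady
Euler flow if
\begin{equation}\label{GS}
  -\Delta_X\phi\,=\,\xi~,\qquad\hbox{where}\quad
  \xi\,=\,f(\psi)+r^{-2}F(\psi)F'(\psi)~,
\end{equation}
and its vorticity is then $\Omega=r\xi e_\theta+B$ with $B=F'(\psi)b$. We take
$f(s)=5f_*(s/\epsilon)$, where $\epsilon>0$ is small, and we treat two cases
in parallel:

\smallskip\noindent
(P) $L=1/\epsilon$ and $f_*(s)=(1+e^{-s})^{-1}$;\\
(W) $L=\infty$, $F=0$, and $f_*$ is smooth and nondecreasing, equal to $0$ for
$s\le0$ and to $1$ for $s\ge1$.

\smallskip
Let $\cG=(-\Delta_X)^{-1}$. Its kernel $(8\pi^2)^{-1}\sum_n|X+nLe_z|^{-3}$ is
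bounded by $C(|X|^{-3}+|X|^{-2})$ and has a gradient bounded by
$C(|X|^{-4}+|X|^{-3})$, uniformly for $L\ge1$. Hence
\begin{equation}\label{Gbound}
  \|\cG g\|_{C^1}\,\le\,C\bigl(\delta\|g\|_{L^\infty}+\delta^{-4}\|g\|_{L^1}\bigr)~,
  \qquad 0<\delta\le1~.
\end{equation}
Let $\oone$ be the indicator function of $\{|X|<1\}$, and
$\phi^*=5\cG\oone-\frac13$. Up to an error $\cO(L^{-3})$, with all
derivatives, $\phi^*$ is Hill's solution
$$
  \phi_H\,=\,\tfrac12(1-|X|^2)\quad\hbox{for }|X|\le1~,\qquad
  \phi_H\,=\,\tfrac13(|X|^{-3}-1)\quad\hbox{for }|X|\ge1~.
$$
Let $E$ be the space of functions of $(r,z)$ that are even in $z$ and bounded
in $C^1$. On a small ball around $\phi^*$ in $E$ we have $\phi\le-1/4$ for
$|X|\ge2$, and we can define the smooth map
$$
  \cF(\phi)\,=\,\phi+\tfrac13-\cG f(r^2\phi)
  \,=\,\phi-\phi^*-\cG\bigl(f(r^2\phi)-5\,\oone\bigr)~.
$$
Its differential $\cF'(\phi)q=q-\cG(Wq)$, where $W=r^2f'(r^2\phi)\ge0$, is a
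compact perturbation of the identity.

\begin{proposition}\label{base}
If $\epsilon$ is small, $\cF$ has a zero $\phi_0\in E$, and
$\|\phi_0-\phi^*\|_{C^1}\to0$ as $\epsilon\to0$. Moreover:\\
i) $\cF'(\phi_0)$ is invertible in $E$;\\
ii) if $W=r^2f'(r^2\phi_0)$ and if $q(r,z)\in L^2(W{\rm d}X)$ satisfies
$\int Wq\dd X=0$, then $\int Wq\,\overline{(q-\cG(Wq))}\dd X>0$ unless $q$ is a
multiple of $\partial_z\phi_0$;\\
iii) all critical points of $\psi_0=r^2\phi_0$ in $\{r>0\}$ are nondegenerate
maxima in the variables $(r,z)$.
\end{proposition}

Existence and the first two properties all come from one compactness argument.

\begin{lemma}\label{compact}
Let $\epsilon_n\to0$ and $\phi_n\in E$ with $\|\phi_n-\phi^*\|_{C^1}\to0$, and
let $W_n$ be the corresponding weights. There are no functions $q_n(r,z)$ and
numbers $\lambda_n\ge1$, $c_n$ such that
$$
  \|q_n\|_{L^\infty}=1~,\qquad
  \|\lambda_nq_n-\cG(W_nq_n)-c_n\|_{L^\infty}\to0~,
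$$
and such that either a) $\lambda_n=1$, $c_n=0$ and $q_n$ is even in $z$, or
b) $\int W_nq_n\dd X=\int W_nq_n\,\partial_z\phi_n\dd X=0$.
\end{lemma}

\proof We have $0\le f_*'(s)\le Ce^{-|s|}$. Outside the shell
$\{\frac12<|X|<2\}$ this gives $W_n\le Ce^{-cr^2/\epsilon_n}$, and in case (W)
$W_n$ vanishes for $|X|\ge2$. That part of $W_n$ is therefore bounded and
$\cO(\epsilon_n)$ in $L^1$, hence negligible by \eqref{Gbound}. In the shell
the radial derivative of $\phi_n$ is at most $-c$. On a ray making an angle
$\vartheta$ with the axis, $\phi_n$ has one zero $|X|=R_n\to1$, and
$W_n\le Ck\exp(-ck\,||X|-R_n|)$ with $k=\sin^2\vartheta/\epsilon_n$. The
integrals of $W_n$ along the rays are thus uniformly bounded. They tend to $5$
if $\sin\vartheta\ne0$, because the radial derivative of $f(r^2\phi_n)$ is
$W_n(\partial_{|X|}\phi_n+2\phi_n/|X|)$, and the last factor is close to $-1$
near the unit sphere.

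It follows that $W_n{\rm d}X$ converges to $5\,{\rm d}\Sigma$, where
${\rm d}\Sigma$ is the surface measure of the unit sphere. Moreover its
restriction to the shell gives mass $\cO(\delta^4)$ to every ball of radius
$\delta$. The functions $\cG(W_nq_n)$ are consequently bounded and
equicontinuous, and tend to zero at infinity uniformly in $n$. In case b),
integration against $W_n$ shows that $c_n$ is bounded, hence so is
$\lambda_n$. Along a subsequence we obtain a uniform limit $q$ on $\R^5$, with
$$
  \|q\|_{L^\infty}=1~,\qquad \lambda q\,=\,5\,\cG(q\,{\rm d}\Sigma)+c~,\qquad
  \lambda\ge1~.
$$
On spherical harmonics of degree $j$ the operator $5\,\cG(\cdot\,{\rm d}\Sigma)$
acts as multiplication by $5/(2j+3)$, and the only harmonic of degree one that
depends on $(r,z)$ alone is $z$. In case a) the trace of $q$ on the sphere has
degree one and is even, so it vanishes. In case b) the trace is orthogonal to
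$1$ and to $\partial_z\phi_H=-z$. Hence $c=0$, and the trace vanishes since
$5/(2j+3)<1$ for $j\ge2$. In both cases $q\equiv0$, a contradiction. \QED

\medskip\noindent{\bf Proof of Proposition~\ref{base}.}
By case a) of the lemma, there is a ball around $\phi^*$ in $E$ on which
$\|q\|_{L^\infty}\le C\|\cF'(\phi)q\|_{L^\infty}$, with radius and constant
independent of the small parameter $\epsilon$. On that ball $\cF'(\phi)$ is
invertible in $E$, and its inverse is bounded for fixed $\epsilon$, by
\eqref{Gbound}. We solve
$$
  \partial_s\phi^s\,=\,-\cF'(\phi^s)^{-1}\cF(\phi^*)~,\quad\phi^0=\phi^*~,
  \qquad\hbox{so that}\quad \cF(\phi^s)=(1-s)\cF(\phi^*)~.
$$
If $\epsilon\to0$ and $\|\phi-\phi^*\|_{L^\infty}\to0$, then
$f(r^2\phi)-5\,\oone\to0$ in $L^1$, hence $\cG(f(r^2\phi)-5\,\oone)\to0$ in
$C^1$. In particular $\cF(\phi^*)=o(1)$ in $C^1$. As long as $s\le1$ and $\phi^s$
stays in the ball, the differential equation gives
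$\|\phi^s-\phi^*\|_{L^\infty}=o(1)$, and then the identity
$\cF(\phi^s)=(1-s)\cF(\phi^*)$ gives $\|\phi^s-\phi^*\|_{C^1}=o(1)$. So the
solution exists up to $s=1$, where it is a zero $\phi_0$ of $\cF$ satisfying i).

By elliptic regularity $\phi_0$ is smooth. The operator $q\mapsto\cG(Wq)$ is
compact and self-adjoint in $L^2(W{\rm d}X)$, and differentiating the equation
we find
\begin{equation}\label{transl}
  \cG(W\partial_z\phi_0)\,=\,\partial_z\phi_0~,\qquad
  \int W\partial_z\phi_0\dd X\,=\,0~.
\end{equation}
If ii) fails, the compression of this operator to $\{1,\partial_z\phi_0\}^\perp$
has an eigenvalue $\lambda\ge1$. By \eqref{transl} the eigenfunction solves
$\lambda q=\cG(Wq)+c$, so it is bounded. Case b) of the lemma excludes this for
small $\epsilon$.

Finally $b[\psi_0]\to b[r^2\phi_H]$ uniformly as $\epsilon\to0$. For $r\le4$
this is the convergence in $C^1$, and for $r\ge4$ it follows from the kernel
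bounds and from $f(\psi_0)\le5e^{-r^2/(4\epsilon)}$ on $\{|X|\ge2\}$. At a
critical point with $r>0$ we have $\partial_z\phi=b_z=0$. For Hill's vortex
$|\partial_z\phi|+|b_z|$ is bounded from below away from the point
$(r,z)=(2^{-1/2},0)$, which is a nondegenerate positive maximum of
$r^2\phi_H$. Near that point $f(\psi_0)\to5$ in $C^1$, hence $\phi_0\to\phi_H$
in $C^2$. This proves iii). \QED

\medskip
From now on $\epsilon$ is fixed. We take it so small that $rf(\psi_0)\le5.5$,
and that every smooth $\phi\in E$ close enough to $\phi_0$ inherits the
following properties of $\phi_H$. The set $S=\{\phi=0\}\subset\cD$ is a radial
graph over the unit sphere, on which $\nabla\phi\ne0$. The function
$w=2\phi(0,\cdot)$ vanishes only at the two poles of $S$, and if $\gamma$ is its
slope at the lower (rear) pole, then
\begin{equation}\label{geom}
  |\gamma-2|<0.01~,\qquad \|\partial_z\phi\|_{L^\infty}<1.01~,\qquad
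  \min(1,\dist(x,S))\le C|\phi(x)|~.
\end{equation}
We write $b_0=b[\psi_0]$ and $\xi_0=f(\psi_0)$. In case (W) the ring of
Theorem~\ref{thm2} is $U=b_0$. In case (P) we add a swirl:

\begin{proposition}\label{swirl}
Assume (P) and fix $\alpha\in\R$. For all small $\eta>0$ there exist a number $K$,
bounded as $\eta\to0$, and a real-analytic solution $\phi\in E$ of \eqref{GS} with
$F(s)=Ks^2e^{-s^2/\eta^2}$, such that \eqref{alpha} holds. As $\eta\to0$ we have
\begin{gather}\label{close}
  \|\phi-\phi_0\|_{L^\infty}+\|\jr\nabla(\phi-\phi_0)\|_{W^{1,\infty}}
  +\|e^r(\xi-\xi_0)\|_{W^{1,\infty}}\,\to\,0~,\\ \label{weak}
  |U_\theta/r|+|B_r/r|+|B|\,\le\,C_0\,\eta\,e^{-r}~,\qquad
  |\nabla B|\,\le\,C_0\,e^{-r}~,
\end{gather}
where $\jr=(1+r^2)^{1/2}$ and $C_0$ is independent of $\eta$.
\end{proposition}

\proof Let $|K|\le K_*$. The new term in \eqref{GS} has the form
$K^2\phi\,\psi^2g(\psi/\eta)$, where $g$ is an entire function with Gaussian
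decay on $\R$. This term and its derivative with respect to $\phi$ are
$\cO(\eta^2e^{-r})$, and its spatial gradient is $\cO(\eta e^{-r})$. By
Proposition~\ref{base}\,i) and the contraction mapping theorem, the perturbed
equation has a solution $\phi=\phi_0+\cO(\eta^2)$ in $E$, which depends
continuously on $K$. The bound on $\xi-\xi_0$ follows, and the kernel bounds
applied to $\phi-\phi_0=\cG(\xi-\xi_0)$ give the rest of \eqref{close}. The
estimates \eqref{weak} follow from the formulas $U_\theta/r=\phi F(\psi)/\psi$
and $B=F'(\psi)b$. The solution is analytic because \eqref{GS} is an elliptic
equation whose right-hand side is analytic in $(X,\phi)$.

The integral $\int_S|\nabla\psi|\dd S$ is continuous in $K$, and converges
uniformly to some $D_0>0$ as $\eta\to0$. Since $F''(0)=2K$, we obtain
\eqref{alpha} from the intermediate value theorem if
$K_*=(1+|\alpha|)/D_0$. \QED

\medskip
In case (P) a Fourier expansion in $z$ shows that, for some constant $c$, the
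function $\phi+\frac13-cr^{-2}$ and its derivatives decay exponentially as
$r\to\infty$. In case (W) we have
$\partial^k(\phi+\frac13)=\cO(|x|^{-3-k})$. Hence $U+\frac23e_z\in H^k(\cD)$ for
all $k$. We now translate the origin to the rear pole, and $U$ becomes a ring in
the sense of Section~\ref{intro}.


\section{Linearization in the absence of swirl}\label{linear}

All fields in this section and the next are axisymmetric. Such a field is
{\em azimuthal} if it is parallel to $e_\theta$, and {\em poloidal} if it is
orthogonal to $e_\theta$. Fix $p\in(3,\infty)$ and let
$\cX=L^{3/2}(\cD)\cap L^p(\cD)$. The Biot-Savart kernel of $\cD$ is bounded by
$C(|x|^{-2}+|x|^{-1})$. By the H\"older and Calder\'on-Zygmund inequalities, the
poloidal velocity $\tilde b$ associated with an azimuthal vorticity $\zeta$
satisfies
\begin{equation}\label{BS}
  \|\tilde b\|_{L^\infty}+\|\nabla\tilde b\|_\cX\,\le\,C\|\zeta\|_\cX~.
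\end{equation}
Therefore $\cK_0\zeta=-r(\tilde b\cdot\nabla\xi_0)e_\theta$ defines a compact
operator on the azimuthal fields in $\cX$. Our first estimate concerns the
azimuthal vorticity.

\begin{proposition}\label{azim}
There exist $\delta_0>0$ and $C_0>0$ such that the following holds. Let $a(t)$ be
a smooth, poloidal, divergence-free field on some time interval, and let $\cK$
be a bounded operator on the azimuthal fields in $\cX$. If
$\nu+\sup_t\|a(t)-b_0\|_{W^{1,\infty}}+\|\cK-\cK_0\|\le\delta_0$, the azimuthal
solutions of
\begin{equation}\label{lineq}
  \partial_t\zeta+a\cdot\nabla\zeta-\frac{a_r}r\,\zeta-\nu\Delta\zeta\,=\,\cK\zeta
\end{equation}
satisfy $\|\zeta(t)\|_\cX\le C_0\,e^{1.3(t-s)}\|\zeta(s)\|_\cX$ for $t\ge s$.
\end{proposition}

\proof Assume first that $\nu=0$, $a=b_0$, $\cK=\cK_0$, and let $\cU_0(t)$ be the
group defined by \eqref{lineq}. Without $\cK_0$ we obtain a group $\cS_0(t)$
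which simply transports $\zeta_\theta/r$, and $\|\cS_0(t)\|\le e^{1.01t}$ by
\eqref{bdef}, \eqref{geom}. A compact perturbation of the generator does not
change the essential growth bound, and any larger growth bound is the real part
of an eigenvalue, see \cite[IV.2.11 and IV.2.12]{EN}. To prove that
$\|\cU_0(t)\|\le Ce^{1.2t}$, it thus suffices to exclude eigenvalues $\lambda$
with $\Re\lambda>1.1$. We use Arnold's energy argument.

An eigenfunction satisfies
$\zeta=\int_0^\infty e^{-\lambda t}\cS_0(t)\cK_0\zeta\dd t$. Since $f'(\psi_0)$ is
constant on streamlines, this means that $\zeta_\theta/r=f'(\psi_0)k$, where
$|k|\le C\jr$ and $(\lambda+b_0\cdot\nabla)k=-\tilde b\cdot\nabla\psi_0$. Set
$q=k/r^2$. Then $\tilde b=b[\tilde\psi]$ with $\tilde\psi=r^2\cG(Wq)$, and by
\eqref{bdef}
\begin{equation}\label{eig}
  \lambda k\,=\,-b_0\cdot\nabla(k-\tilde\psi)~.
\end{equation}
The operator $b_0\cdot\nabla$ is skew-adjoint in $L^2(f'(\psi_0){\rm d}x)$, and its
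domain contains $k$, $\tilde\psi$ and $r^2$. The scalar product of that space
satisfies $\pi(r^2q_1,r^2q_2)=\int Wq_1\overline{q_2}\dd X$. Testing \eqref{eig}
with $r^2$, and using \eqref{transl}, we find
$$
  \lambda\int Wq\dd X\,=\,-2\int W\bigl(q-\cG(Wq)\bigr)\partial_z\phi_0\dd X\,=\,0~.
$$
Testing with $k-\tilde\psi$ and taking real parts, we see that the Hermitian form
in Proposition~\ref{base}\,ii) vanishes at $q$. Thus $q$ is a multiple of
$\partial_z\phi_0$, so that $k=\tilde\psi$ where $W>0$. Then \eqref{eig} gives
$\zeta=0$.

In the general case, let $\cS(t,s)$ be the evolution operator of \eqref{lineq}
without $\cK$. For small $\delta_0$ we have $\|\cS(t,s)\|\le e^{1.1(t-s)}$. If
$\zeta\in C_c^\infty$, Duhamel's formula gives
$\|\cS(t,s)\zeta-\cS_0(t-s)\zeta\|_\cX=\cO(\delta_0)$ for bounded $t-s$. Since
$\cK_0$ is compact, $\|\cS(t,s)\cK-\cS_0(t-s)\cK_0\|$ tends to zero with
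$\delta_0$, uniformly for bounded $t-s$. Now \eqref{lineq} can be written as
$$
  \zeta-\cJ\zeta\,=\,\cS(\cdot,s)\zeta(s)~,\qquad
  (\cJ\zeta)(t)\,=\,\int_s^t\cS(t,t')\cK\zeta(t')\dd t'~.
$$
We use the norm $\sup_te^{-1.3(t-s)}\|\zeta(t)\|_\cX$. By dominated convergence,
$\cJ$ is close in operator norm to the operator $\cJ_0$ with kernel
$\cS_0(t-t')\cK_0$. The inverse of $1-\cJ_0$ is the identity plus the operator
with kernel $\cU_0(t-t')\cK_0$, which is bounded. Hence $1-\cJ$ has a uniformly
bounded inverse if $\delta_0$ is small. \QED

\medskip
The poloidal vorticity $\beta$ obeys, to leading order,
$\partial_t\beta+b\cdot\nabla\beta=\beta\cdot\nabla b$, and it does grow like
$e^{\gamma t}$. That rate is halved if the axial component is multiplied by
$\rho=r/\jr$. Indeed, along trajectories the pair $(\beta_r,\rho\beta_z)$ evolves
with the matrix
\begin{equation}\label{Adef}
  A\,=\,\begin{pmatrix}\partial_rb_r&\rho^{-1}\partial_zb_r\\
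  \rho\,\partial_rb_z&\partial_zb_z+b_r\rho'/\rho\end{pmatrix}~.
\end{equation}
By \eqref{bdef} the entries of $A$ are smooth on $\cD$, have bounded derivatives,
and tend to zero at infinity. Let $A_0$ be the matrix associated with $b_0$.

\begin{proposition}\label{metric}
There is a smooth axisymmetric field $N$ of invertible $2\times2$ matrices, with
$N$, $N^{-1}$ and all their derivatives bounded, such that the symmetric part of
$(b_0\cdot\nabla N+NA_0)N^{-1}$ is everywhere at most $1.1$.
\end{proposition}

\proof Let $\cC_t(x)$ be the fundamental matrix of $A_0$ along the trajectory of
$b_0$ issued from $x$. This cocycle extends continuously to the one-point
compactification of the meridian domain $\{r\ge0\}$. For a continuous linear
cocycle over a flow on a compact metric space, the limit of
$t^{-1}\log\sup_x\|\cC_t(x)\|$ is the supremum of the top Lyapunov exponents of
the ergodic invariant probability measures \cite{Sch,SS}.

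Here every recurrent point is stationary or periodic. This is clear on the axis,
and elsewhere it holds because the first integral $\psi_0$ is injective on short
transversals. At infinity $A_0=0$. At the poles $A_0$ is triangular with diagonal
entries $\pm\partial_z\phi_0$, so the exponents are less than $1.01$. Off the axis
$\cC_t$ is conjugate, through ${\rm diag}(1,\rho)$, to the differential of the
meridian flow. The exponents vanish at the stationary points, by
Proposition~\ref{base}\,iii). They vanish on periodic orbits too, since the
monodromy matrix has determinant one and fixes the direction of the flow.

Thus $\sup_x\|\cC_{t_0}(x)\|\le e^{1.1t_0}$ for some $t_0>0$. The matrix
$M=\int_0^{t_0}e^{-2.2t}\cC_t^\top\cC_t\dd t$ is uniformly positive definite, has
bounded derivatives, and satisfies
$$
  b_0\cdot\nabla M+A_0^\top M+MA_0\,=\,2.2\,M+e^{-2.2t_0}\cC_{t_0}^\top\cC_{t_0}-1
  \,\le\,2.2\,M~.
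$$
We take $N=M^{1/2}$. \QED


\section{Estimates over logarithmic times}\label{estimates}

Let $U=b+U_\theta e_\theta$ be one of the rings of Section~\ref{rings}, and let
$V\in C_c^\infty(\cD)$ be azimuthal. The solution of \eqref{NS} with initial data
$U+\nu V$ is axisymmetric, and we decompose it as
$$
  u^\nu=U+v~,\qquad v=\tilde b+v_\theta e_\theta~,\qquad
  \zeta=\curl\tilde b~,\qquad \beta=\curl(v_\theta e_\theta)~.
$$
It remains smooth as long as $\|v\|_{H^5}$ is bounded. Moreover $\curl v$ solves a
linear parabolic equation with bounded coefficients and rapidly decaying data and
source, so $\zeta,\beta\in\cX$. With $a=b+\tilde b$ and
$D=\partial_t+a\cdot\nabla-\nu\Delta$, acting on Cartesian components, the
vorticity equation splits into
\begin{align}\label{zetaeq}
  D\zeta-\frac{a_r}r\zeta&\,=\,\cK\zeta+\nu\Delta(r\xi e_\theta)
  -\frac2r\bigl(U_\theta\beta_r+v_\theta B_r+v_\theta\beta_r\bigr)e_\theta~,\\
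  \label{betaeq}
  D\beta&\,=\,\beta\cdot\nabla b+h~,\qquad
  h\,=\,\nu\Delta B+(B+\beta)\cdot\nabla\tilde b-\tilde b\cdot\nabla B~,
\end{align}
where $\cK\zeta=-r(\tilde b\cdot\nabla\xi)e_\theta$. Since
$rv_\theta=\int_0^r\beta_z\,r'\dd r'$ and $\partial_zv_\theta=-\beta_r$, we have
\begin{equation}\label{swirlgrad}
  \|\nabla(v_\theta e_\theta)\|_{L^\infty}\,\le\,C\|\beta\|_{L^\infty}~.
\end{equation}

Until the continuation argument of Section~\ref{formation}, we assume that $\nu$ is
small and that the solution is smooth on an interval $[0,t_*]$ where
\begin{equation}\label{standing}
  t_*\,\le\,1.2\,T_\nu~,\qquad \|\tilde b(t)\|_{W^{1,\infty}}\,\le\,\delta_1~.
\end{equation}
The constant $\delta_1>0$ is chosen below. We set
$$
  \iota(t)\,=\,\|\tilde b(t)\|_{L^\infty}+\|\nabla v(t)\|_{L^\infty}~,\qquad
  I(t)\,=\,\int_0^t\iota(t')\dd t'~,
$$
and we write $f_1\lesssim f_2$ if $f_1\le Ce^{CI(t)}f_2$, with $C$ independent of
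$\nu$, $t$ and $t_*$. Constants denoted by $C_0$ are also independent of $\eta$.

\begin{lemma}\label{crude}
There exists $\Lambda\ge4$, depending only on $b_0$, such that
$\|v(t)\|_{H^5}\lesssim\nu e^{\Lambda t}$ if $\eta$ is small.
\end{lemma}

\proof We have
$\partial_tv+(U+v)\cdot\nabla v+v\cdot\nabla U+\nabla\tilde p=\nu\Delta v+\nu\Delta U$,
and $\|\nabla U\|_{L^\infty}\le\|\nabla b_0\|_{L^\infty}+1$. The usual energy and
commutator estimates give
\begin{align*}
  \frac{\rm d}{{\rm d}t}\|v\|_{L^2}&\,\le\,\|\nabla U\|_{L^\infty}\|v\|_{L^2}+C\nu~,\\
  \frac{\rm d}{{\rm d}t}\|v\|_{H^5}&\,\le\,C_*\bigl(\|\nabla U\|_{L^\infty}+\iota\bigr)
  \|v\|_{H^5}+C\|v\|_{H^4}+C\nu~,
\end{align*}
where $C_*$ depends only on $\cD$. The higher derivatives of $U$ enter only
through $C$. As $C\|v\|_{H^4}\le\|v\|_{H^5}+C'\|v\|_{L^2}$, Gronwall's lemma
concludes. \QED

\medskip
The same bound holds for $\tilde b$ and $v_\theta e_\theta$, which are the even and
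odd parts of $v$ under reflection in a meridian plane. We now fix $p>3$ so large
that $3\Lambda/(p+3)\le0.1$. The parameter $\eta$ is chosen only after $p$.
Consider the pair of smooth vector fields
$$
  Y\,=\,(Y_1,Y_2)\,=\,(\beta_re_r\,,\,\rho\beta_ze_r)~.
$$

\begin{proposition}\label{slow}
If $\eta$ and $\delta_1$ are small enough, then
$$
  \|\tilde b(t)\|_{W^{1,\infty}}+\|Y(t)\|_{L^\infty}\,\lesssim\,\nu\,e^{1.5t}~.
$$
\end{proposition}

\proof The field $n=\rho e_r=x_h/\jr$ is smooth with bounded derivatives, and
\eqref{betaeq} gives
\begin{align}\nonumber
  DY&\,=\,AY+(h_re_r,h_zn)+\Bigl(0\,,\,\frac{\tilde b_r\rho'}{\rho}Y_2
  -2\nu\nabla\beta_z\cdot\nabla n-\nu\beta_z\Delta n\Bigr)~,\\ \label{betaz}
  D\beta_z&\,=\,2\partial_z\phi\,\beta_z+(\partial_rb_z)\,\beta_r
  +(\jr\partial_r\partial_z\phi)\,\rho\beta_z+h_z~.
\end{align}
The two middle terms in \eqref{betaz} are bounded by $C_0|Y|$. Let
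$\cY=(NY,\delta e^{-0.8t}\beta_z)$, where $N$ is given by
Proposition~\ref{metric} and $\delta>0$ is a small constant independent of $\eta$.
Note that $2\partial_z\phi-0.8\le1.22$, and that $A\to A_0$ and $b\to b_0$
uniformly as $\eta\to0$, by \eqref{close}. If $\delta,\delta_1,\eta$ are small, we
thus have $D\cY=\cA\cY+\cR$, where
$$
  \cY\cdot\cA\cY\,\le\,1.25\,|\cY|^2~,\qquad
  |\cR|\,\le\,C_0|h|+C_0\,\nu e^{0.8t}\bigl(|\nabla\cY|+|\cY|\bigr)~.
$$
We multiply by $|\cY|^{s-2}\cY$, with $s=3/2$ and $s=p$, and integrate. The
viscous term yields at least $\frac\nu2\int|\cY|^{s-2}|\nabla\cY|^2\dd x$, which
absorbs the gradient term in $\cR$ at the cost of
$C_0\nu e^{1.6t}\int|\cY|^s\dd x$. By \eqref{geom} and \eqref{standing},
$\nu e^{1.6t}\le\nu^{0.03}$. Moreover
$\|h\|_\cX\le C\nu+C_0(1+\iota)\|\zeta\|_\cX$ by \eqref{weak} and \eqref{BS}.
Hence, for small $\nu$,
\begin{equation}\label{Yint}
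  \|Y(t)\|_\cX\,\le\,C\nu e^{1.3t}+C_0\int_0^te^{1.3(t-t')}
  (1+\iota(t'))\|\zeta(t')\|_\cX\dd t'~.
\end{equation}

Next we apply Proposition~\ref{azim} to \eqref{zetaeq}, which is possible by
\eqref{close} and \eqref{standing}. We have $|v_\theta/r|\le C_0\iota$. Also
$|v_\theta(r,z)|\le\jr\int_0^1|Y(sr,z)|\dd s$, so that
$\|v_\theta/\jr\|_{L^p}\le C_0\|Y\|_{L^p}$ because $p>2$. Using \eqref{weak} we
obtain
\begin{equation}\label{zetaint}
  \|\zeta(t)\|_\cX\,\le\,C\nu e^{1.3t}+C_0\int_0^te^{1.3(t-t')}
  (\eta+\iota(t'))\|Y(t')\|_\cX\dd t'~.
\end{equation}
(In case (W) we have $U_\theta=0$ and $B=0$, and $\eta$ is any small number.) By
\eqref{Yint} and \eqref{zetaint}, the function
$g=e^{-1.3t}(\|\zeta\|_\cX+\sqrt\eta\,\|Y\|_\cX)$ satisfies
$g(t)\le C\nu+\int_0^t(C_0\sqrt\eta+C\iota)g\dd t'$. We fix $\eta$ so that
$C_0\sqrt\eta\le0.1$, and conclude that
$$
  \|\tilde b\|_{L^\infty}+\|\nabla\tilde b\|_{L^p}+\|Y\|_{L^p}\,\lesssim\,\nu e^{1.4t}~.
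$$
It remains to apply the inequality
$\|g\|_{L^\infty}\le C\|g\|_{L^p}^{p/(p+3)}\|g\|_{W^{1,\infty}}^{3/(p+3)}$ to
$\nabla\tilde b$ and $Y$, using Lemma~\ref{crude} and our choice of $p$. \QED


\section{Formation of Burgers vortices}\label{formation}

The ring $U$ is now fixed, and only the component $\beta_z$ remains to be
determined. We construct an explicit approximation $Z$, compare it with $\beta_z$
on the surface $S$, and then propagate that information.

Off the poles, $|b|=r|\nabla\phi|$ does not vanish on $S$, so each meridian of $S$
is a single trajectory from the front pole to the rear one. Near either pole
$r^2$ is a coordinate on the meridian, and $b\cdot\nabla r^2=-2r^2\partial_z\phi$,
where $2\partial_z\phi=\pm\gamma+\cO(r^2)$ is a smooth function of $r^2$. Hence
there is a unique axisymmetric function $s:S\to[0,\infty]$ such that
$$
  b\cdot\nabla s\,=\,-\gamma s~,\qquad s\,=\,r^2(1+\cO(r^2))\quad
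  \hbox{near the rear pole}~.
$$
Moreover $s$ near the rear pole, and $1/s$ near the front pole, are smooth
functions of $r^2$ with a simple zero. We define functions of $s$ by
\begin{equation}\label{HP}
  H\,=\,\bigl(F''(0)|\nabla\psi|^2-b\cdot\nabla(rV_\theta)\bigr)\Big|_S~,\qquad
  P(s)\,=\,\frac{2H(s)}{\gamma s}~.
\end{equation}
As $H$ is smooth on $S$ and vanishes at both poles, $P$ is smooth on $[0,\infty)$
and $|P^{(k)}(s)|\le C_k(1+s)^{-2-k}$.

Let $\Theta(y,\vartheta)$ be the solution of $\partial_\vartheta\Theta=\Delta_y\Theta$
in $\R^2$ with initial data $P(|y|^2)$. Then
\begin{equation}\label{heat}
  |\partial_y^k\Theta(y,\vartheta)|\,\le\,C_k(1+\vartheta+|y|^2)^{-1-k/2}~.
\end{equation}
For $|y|^2\le1+\vartheta$ this is the usual smoothing estimate. Otherwise one splits
the data smoothly at radius $|y|/2$, and puts the derivatives on the heat kernel for
the inner part and on the data for the outer part.

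Next let $m>0$ be the smooth solution on $J$ of $wm'=(w'-\gamma)m$ with $m(0)=1$, and
let $d(z)=\min(1,\dist(z,\partial J))$. At a finite end of $J$ we have $w'=-\gamma$,
so $m/d^2$ and $\sigma/d$ are smooth and positive up to that end. In case (W), $m$
decays exponentially as $z\to-\infty$. Thus
\begin{equation}\label{mbound}
  m\le Cd^2~,\qquad \sigma\le Cd~,\qquad
  |\partial_z^k\log m|+|\partial_z^k\log\sigma|\le Cd^{-k}\quad(k=1,2)~.
\end{equation}
For $z\in J$ we define
\begin{equation}\label{Zdef}
  Z(x,t)\,=\,\nu\mu\,\Theta\bigl(\sqrt\mu\,x_h,\vartheta\bigr)~,\qquad
  \mu\,=\,e^{\gamma t}m(z)~,\qquad \vartheta\,=\,\frac{\nu\mu}{\sigma(z)}~.
\end{equation}
It follows from \eqref{heat} and \eqref{mbound} that
\begin{equation}\label{Zbound}
  |Z|+|r\partial_rZ|+d\,|\partial_zZ|+d^2|\partial_z^2Z|\,\le\,
  C\min\bigl(\nu\mu\,,\,\sigma\,,\,\nu/r^2\bigr)~.
\end{equation}
We extend $Z$ in the same way as $\sigma$, and then $Z(t)\in W^{2,\infty}(\cD)$.
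Finally we introduce the scalar operator
$$
  \cL\,=\,D-2\partial_z\phi+K_1\rho^2~,
$$
where $K_1$ is a large constant. The damping $K_1\rho^2$ is harmless, since
$\rho\beta_z$ is already under control, and it allows us to reach the exact rate
$\gamma$. Let $\cU(t,t')$ be the evolution operator of $\cL$, which preserves
positivity, and let $R=\beta_z-Z$.

\begin{lemma}\label{scalar}
If $K_1$ is large enough, then for $0\le t'\le t\le t_*$:\\
i) $\cU(t,t')1\lesssim e^{\gamma(t-t')}$;\\
ii) $\cU(t,t')\Psi\lesssim1+\sqrt\nu\,e^{\gamma t}$, where $\Psi=(\phi^2+\nu)^{1/2}$;\\
iii) $\|\cL R(t)\|_{L^\infty}\lesssim(1+\iota(t))\,\nu e^{1.5t}$.
\end{lemma}

\proof We shall use the bound
\begin{equation}\label{axis}
  |b_z-w|+|2\partial_z\phi-w'|+|b_r/r+w'/2|\,\le\,C\rho^2~.
\end{equation}
i) The set $\{w'\ge\gamma\}$ is a compact subset of $J$. Let
$\chi\in C_c^\infty(J;[0,1])$ be equal to one on it. As $w$ takes both signs on $J$,
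we can find $\chi_1\in C_c^\infty(J)$ with $w\chi_1\ge0$ such that
$\chi m'/m+\chi_1$ has zero integral. Its primitive $\varphi\in C_c^\infty(J)$
satisfies $w\varphi'\ge w'-\gamma$. By \eqref{axis}, for large $K_1$,
$$
  \cL\,e^{\gamma t+\varphi(z)}\,\ge\,-C(\nu+\iota)\,e^{\gamma t+\varphi(z)}~.
$$
The claim follows from the maximum principle, because $\nu t\le1$.

\noindent ii) From \eqref{bdef} we get $b\cdot\nabla\phi=2\phi\,\partial_z\phi$. Hence
$(b\cdot\nabla-2\partial_z\phi)\Psi=-2\nu\partial_z\phi/\Psi$, and
$\cL\Psi\ge-C(\sqrt\nu+\|\tilde b\|_{L^\infty})$. By Duhamel's formula, i) and
Proposition~\ref{slow},
$$
  \cU(t,t')\Psi\,\lesssim\,1+\int_{t'}^te^{\gamma(t-t'')}
  \bigl(\sqrt\nu+\nu e^{1.5t''}\bigr)\dd t''\,\lesssim\,1+\sqrt\nu\,e^{\gamma t}~.
$$

\noindent iii) By \eqref{betaz} we have $|\cL\beta_z|\le C|Y|+|h|$, and
Proposition~\ref{slow} gives the required bound for this term. Let
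$D_0=\partial_t+w\partial_z-\frac12w'r\partial_r$. We have $D_0\mu=w'\mu$ and
$D_0(\sqrt\mu\,x_h)=0$, and $D_0\vartheta=\nu\mu\,(w/\sigma)'=\nu\mu$ because
$w/\sigma=z$. Therefore
$$
  D_0Z\,=\,w'Z+\nu\Delta_{x_h}Z~.
$$
This is Lundgren's transformation, performed along the trajectories on the axis.
Using \eqref{Zbound} and \eqref{axis} we deduce that
$$
  |\cL Z|\,\le\,C\,\frac{\nu\min(\mu,1)}{d}+C\|\tilde b\|_{W^{1,\infty}}\frac\sigma d
  +C\,\frac{\nu^2\mu}{d^2}\,\le\,C\bigl(\nu e^{\gamma t/2}
  +\|\tilde b\|_{W^{1,\infty}}+\nu^2e^{\gamma t}\bigr)~,
$$
where we used $\min(\mu,1)\le\sqrt\mu$ and \eqref{mbound}. The right-hand side is
$\lesssim\nu e^{1.5t}$. \QED

\medskip
The next lemma identifies the profile. It will be used at an early time, when
viscosity has not yet affected the small scales.

\begin{lemma}\label{match}
We have $|R(x,t)|\lesssim\nu e^{1.5t}+\nu e^{2\Lambda t}\,\Psi(x)$ for all $x\in\cD$.
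\end{lemma}

\proof By Lemma~\ref{crude} and \eqref{Zdef},
$\|R\|_{W^{1,\infty}}\lesssim\nu e^{\Lambda t}$. In view of \eqref{geom}, it is
therefore enough to prove that
\begin{equation}\label{onS}
  |R|\,\lesssim\,\nu e^{1.5t}+\nu^2e^{2\Lambda t}\qquad\hbox{on }S~.
\end{equation}
Since $b\cdot\nabla\psi=0$, equation \eqref{betaeq} implies
$$
  (\partial_t+b\cdot\nabla)(\beta\cdot\nabla\psi)\,=\,
  \bigl(\nu\Delta B+B\cdot\nabla\tilde b-\tilde b\cdot\nabla B+h_1\bigr)\cdot\nabla\psi~,
$$
where $h_1=\nu\Delta\beta+\beta\cdot\nabla\tilde b-\tilde b\cdot\nabla\beta$ satisfies
$|h_1|\lesssim\nu^2e^{2\Lambda t}$. On $S$ we have $B=0$, and
$\tilde b\cdot\nabla B=F''(0)(\tilde b\cdot\nabla\psi)\,b$ is orthogonal to
$\nabla\psi$. So the terms linear in $\tilde b$ disappear. Next
$\Delta B=b[\Delta_*F(\psi)]$, where
$\Delta_*=\partial_r^2-r^{-1}\partial_r+\partial_z^2$, and
$\Delta_*F(\psi)=F''(0)|\nabla\psi|^2$ on $S$. As $b$ is tangent to $S$, we deduce
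from \eqref{bdef} the identity
\begin{equation}\label{kelvin}
  (\partial_t+b\cdot\nabla)\bigl(\beta\cdot\nabla\psi+\nu F''(0)|\nabla\psi|^2\bigr)
  \,=\,h_1\cdot\nabla\psi\qquad\hbox{on }S~.
\end{equation}
At $t=0$ the quantity in parentheses equals $\nu H$. We integrate \eqref{kelvin} along
the trajectory arriving at a given point at time $t$. That trajectory starts from the
point with coordinate $se^{\gamma t}$, and $r(t')^2\le e^{2.02(t-t')}r(t)^2$. Since
$\nabla\psi=r^2\nabla\phi$ on $S$ and $|\beta_r|\le|Y|$, we obtain
\begin{equation}\label{trace}
  \bigl|\beta_z\,\partial_z\phi-\nu\,r^{-2}H(se^{\gamma t})\bigr|\,\lesssim\,
  \nu e^{1.5t}+\nu^2e^{2\Lambda t}\qquad\hbox{on }S~.
\end{equation}

Away from the poles $|\beta_z|\le C|Y|$ and $|Z|\le C\nu$, so \eqref{onS} holds. Near
the poles $|\partial_z\phi|$ is bounded from below. Near the front pole
$|H(se^{\gamma t})|\le C/s\le Cr^2$, so \eqref{trace} bounds $\beta_z$ as required.
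There we also have $d\le Cr$, so that
$|Z|\le C\nu\sqrt\mu/r\le C\nu e^{\gamma t/2}$ by \eqref{Zbound}. Near the rear pole
the ratios $s/r^2$, $2\partial_z\phi/\gamma$ and $\mu/e^{\gamma t}$ are all equal to
$1+\cO(r^2)$ on $S$. Since $sP(s)$ and $s^2P'(s)$ are bounded,
$$
  \frac{\nu H(se^{\gamma t})}{r^2\partial_z\phi}\,=\,
  \nu\mu\,(1+\cO(r^2))\,P\bigl(\mu r^2(1+\cO(r^2))\bigr)\,=\,
  \nu\mu P(\mu r^2)+\cO(\nu)~.
$$
On the other hand $|Z-\nu\mu P(\mu r^2)|\le C\nu\mu\vartheta\le C\nu^2e^{2\gamma t}$ in
that region. Together with \eqref{trace}, this proves \eqref{onS}. \QED

\medskip
We can now close the estimates. Let
$\cE(t)=\|\tilde b\|_{W^{1,\infty}}+\|\beta_r\|_{L^\infty}+\|R\|_{L^\infty}$, so that
\begin{equation}\label{final}
  \|\omega^\nu(t)-\Omega-Z(t)e_z\|_{L^\infty}\,\le\,C\cE(t)~.
\end{equation}

\begin{proposition}\label{main}
There exists $\kappa>0$ such that, for small $\nu$, the solution is smooth on
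$[0,(1{+}\kappa)T_\nu]$ and satisfies $\cE(t)\le\nu^\kappa$ there. Moreover
$\cE(t)\le C\nu e^{\gamma t}$ for $t\le T_\nu$.
\end{proposition}

\proof Assume \eqref{standing}. We apply Duhamel's formula to $R$ on an interval
$[t_1,t]$, using Lemma~\ref{match} at time $t_1$ and then Lemma~\ref{scalar}. This gives
$$
  \|R(t)\|_{L^\infty}\,\lesssim\,\nu\,e^{\gamma t-(\gamma-1.5)t_1}
  +\nu\,e^{2\Lambda t_1}\bigl(1+\sqrt\nu\,e^{\gamma t}\bigr)~.
$$
We have $\sqrt\nu\le e^{-0.8t}$ by \eqref{standing}. Choosing $t_1=t/(5\Lambda)$ and
recalling Proposition~\ref{slow}, we find
\begin{equation}\label{Ebound}
  \cE(t)\,\le\,Ce^{CI(t)}\,\nu\,e^{(\gamma-\kappa_0)t}~,\qquad
  \kappa_0\,=\,\frac1{12\Lambda}~.
\end{equation}
Let $\kappa\in(0,0.2]$, and consider the maximal interval in $[0,(1{+}\kappa)T_\nu]$,
starting at zero, on which the solution is smooth and $\cE\le\nu^\kappa$. It is
nontrivial since $\cE(0)=\cO(\nu)$, and \eqref{standing} holds on it for small $\nu$.
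By \eqref{swirlgrad} and \eqref{Zbound},
$$
  \iota(t)\,\le\,C\nu^\kappa+C\min(1,\nu e^{\gamma t})~,\qquad\hbox{hence}\qquad
  I(t)\,\le\,C+C(t-T_\nu)_+
$$
as soon as $\nu^\kappa T_\nu\le1$, with $C$ independent of $\kappa$. Then
\eqref{Ebound} gives $\cE\le C\nu^{\kappa_0/\gamma-C\kappa}$. We choose $\kappa$ so
that this exponent is at least $2\kappa$. For small $\nu$ we get
$\cE\le\frac12\nu^\kappa$, while $\|v\|_{H^5}$ stays bounded by Lemma~\ref{crude}. The
maximal interval is therefore the whole of $[0,(1{+}\kappa)T_\nu]$. The last assertion
follows from \eqref{Ebound}, since $I(T_\nu)\le C$. \QED

\medskip
It remains to compare $Z$ with \eqref{Bdef}. If
$G_\vartheta(y)=\vartheta^{-1}G(y/\sqrt\vartheta)$ denotes the heat kernel, then in the
notation of \eqref{Zdef}
\begin{equation}\label{Bheat}
  \cB^{\alpha,\nu}\,=\,\alpha\,\nu\mu\,G_\vartheta(\sqrt\mu\,x_h)\,e_z~.
\end{equation}

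\medskip\noindent{\bf Proof of Theorem~\ref{thm1}.}
We take the ring of Proposition~\ref{swirl} and $V=0$. For small $\eta$ we have
$\|\Omega\|_{L^\infty}\le6$. Estimate \eqref{before} follows from \eqref{Zbound},
\eqref{final} and Proposition~\ref{main}. Here $H=F''(0)r^4|\nabla\phi|^2$, so
$P(s)=\cO(s^{-3})$ and the radial function $P(|y|^2)$ has a finite second moment. Along
a meridian of $S$ the element of time is
$|{\rm d}s|/(\gamma s)=r\dd l/|\nabla\psi|$, where ${\rm d}l$ is arc length. Hence,
by \eqref{alpha},
$$
  \int_{\R^2}P(|y|^2)\dd y\,=\,2\pi\int_0^\infty H(s)\frac{{\rm d}s}{\gamma s}
  \,=\,F''(0)\int_S|\nabla\psi|\dd S\,=\,\alpha~.
$$
A second-order Taylor expansion of the heat kernel now gives
$|\Theta-\alpha G_\vartheta|\le C\vartheta^{-2}$ for all $\vartheta>0$. Both ends of $J$
are finite, so $\sigma^2\le Cm$, and by \eqref{Bheat}
$$
  |Ze_z-\cB^{\alpha,\nu}|\,\le\,\frac{C\nu\mu}{\vartheta^2}\,=\,
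  \frac{C\sigma^2}{\nu e^{\gamma t}m}\,\le\,Ce^{-\gamma(t-T_\nu)}~.
$$
Together with \eqref{final} and Proposition~\ref{main}, this proves \eqref{after}. \QED

\medskip\noindent{\bf Proof of Theorem~\ref{thm2}.}
We are in case (W). Given $n\ge1$, let
$g(s)=\frac\alpha{2\pi}(e^{-s/(4n)}-e^{-s/4})$. The function $g/r^2$ is smooth on $S$.
We extend it to an axisymmetric function $\tilde g\in C_c^\infty(\R^3)$ and set
$V=\tilde g\,re_\theta$. Then $H=\gamma sg'$ and $P=2g'$, which means that
$\Theta=\alpha(G_{1+\vartheta}-G_{n+\vartheta})$. By \eqref{Bheat},
$$
  |Ze_z-\cB^{\alpha,\nu}|\,\le\,C|\alpha|\Bigl(\frac{\sigma}{1+\vartheta}
  +\frac{e^{\gamma(t-T_\nu)}}{n}\Bigr)~,\qquad
  \vartheta\,=\,e^{\gamma(t-T_\nu)}\,\frac m\sigma~,
$$
with $C$ independent of $n$. As $\sigma$ vanishes at both ends of $J$, the first term
tends to zero uniformly in $z$ when $t-T_\nu\to\infty$. We choose $\tau$ so that its
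contribution is at most $\delta/3$ for $t-T_\nu\ge\tau$. We then choose $n$ so that the
second term contributes at most $\delta/3$ for $t-T_\nu\le\tau+\delta^{-1}$. This fixes
$V$, and \eqref{final} and Proposition~\ref{main} give the result for small $\nu$. \QED

\medskip
We end with two consequences of Theorem~\ref{thm1}, and with some questions that it
leaves open.

\medskip\noindent{\bf a)} The exact solution \eqref{burgers} is a local limit of our
flows. Let $t_\nu\le(1{+}\kappa)T_\nu$ with $t_\nu-T_\nu\to\infty$. Since
$\|\tilde b\|_{W^{1,\infty}}\le\nu^\kappa$, the field $u^\nu(t_\nu)$ vanishes at a point
$x_\nu=\cO(\nu^\kappa)$ of the axis. Then
$$
  (\nu\gamma)^{-1/2}\,u^\nu\bigl(x_\nu+\sqrt{\nu/\gamma}\,x\,,\,t_\nu\bigr)
  \,\longrightarrow\,\Bigl(-\frac{x_h}2,z\Bigr)
  +\frac{\alpha}{2\pi r}\bigl(1-e^{-r^2/4}\bigr)e_\theta
  \qquad\hbox{in }C^1_{\rm loc}(\R^3)~.
$$
For the poloidal part this holds because
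$\nabla b(0)=\gamma\,{\rm diag}(-\frac12,-\frac12,1)$ and $\nabla\tilde b\to0$. For the
swirl it follows from \eqref{after}, from $B(0)=0$, and from the formulas preceding
\eqref{swirlgrad}.

\medskip\noindent{\bf b)} Exact symmetry of the data is not needed. There exists $k$ such
that \eqref{before} and \eqref{after} hold for all divergence-free data $u_0$ with
$\|u_0-U\|_{H^3}\le\nu^k$. Indeed, let $\tilde u$ be the difference between that solution
and $u^\nu$. We know that $\|\nabla u^\nu\|_{L^\infty}\le C$. As long as
$\|\nabla\tilde u\|_{L^\infty}\le1$, the energy estimates of Lemma~\ref{crude} give
$\|\tilde u\|_{L^2}\le\nu^ke^{Ct}$ and $\|\tilde u\|_{H^3}\le Ce^{Ct}$. Thus
$\|\nabla\tilde u\|_{L^\infty}\le C\|\tilde u\|_{L^2}^{1/6}\|\tilde u\|_{H^3}^{5/6}\le\nu$
for $t\le(1{+}\kappa)T_\nu$, if $k$ is large.

\medskip\noindent{\bf c)} The periodicity in Theorem~\ref{thm1} has a simple reason. If
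$F$ is smooth and $F''(0)\ne0$, there is swirl on the streamlines just outside $S$. In
$\R^3$ these streamlines are unbounded, and the energy would be infinite. We do not know
whether a single smooth datum of finite energy in $\R^3$ can produce a Burgers vortex for
all small $\nu$. Nor do we describe the solution after time $(1{+}\kappa)T_\nu$, a
limitation that comes from the factor $e^{CI(t)}$ in our estimates.

\medskip\noindent{\bf d)} The vortices obtained here are axisymmetric. It is natural to
expect that the asymmetric Burgers vortices of \cite{GW2,Ma} form in the same way, at a
stagnation point with two different rates of compression. To prove this one would need
the analogue of Section~\ref{linear} for a background flow without rotational symmetry.

\end{document}
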